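\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\def\R{\mathbb{R}}
\def\cN{\mathcal{N}}
\def\cA{\mathcal{A}}
\def\cW{\mathcal{W}}
\def\cD{\mathcal{D}}
\def\cV{\mathcal{V}}
\def\cK{\mathcal{K}}
\def\eps{\varepsilon}
\def\sg{\varsigma}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\title{Flexibility of smooth conformal embeddings in dimension $n(n+1)/2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every Riemannian manifold of dimension $n\ge 3$, compact or not, has a smooth conformal embedding in the Euclidean space of dimension $n(n+1)/2$. This extends to all dimensions the theorem of Garsia and R\"uedy on Riemann surfaces in $\R^3$, and the dimension cannot be lowered by more than one. More generally, a spacelike embedding in a pseudo-Riemannian manifold with at least $n(n+1)/2$ spacelike dimensions, or at least $n(n-1)/2$ timelike ones, is a $C^0$-limit of smooth conformal embeddings.
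\end{abstract}

\maketitle

\section{Introduction}

A submanifold of a Euclidean space inherits a conformal structure. One would like to know how large the space must be for all conformal structures to arise in this way. That is, given a Riemannian manifold $(\Sigma,g)$ of dimension $n$, for which $q$ can we find a smooth embedding $F:\Sigma\to\R^q$ such that $F^*g_{euc}=\lambda g$ for some positive function $\lambda$? Throughout, smooth means $C^\infty$, manifolds have no boundary, and
$$N=\frac{n(n+1)}2,\qquad k=N-n=\frac{n(n-1)}2 .$$

In class $C^1$, the Nash--Kuiper theorem \cite{Nash54,Kuiper} reduces the question to topology. In class $C^\infty$, conformality is a system of $N-1$ equations, and a general metric requires $q\ge N-1$. Jacobowitz and Moore \cite{JM} proved that $N-1$ is enough locally for analytic metrics, and the smooth local problem is studied in the recent preprint \cite{YW}.

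The global problem is well understood for surfaces. Garsia \cite{Garsia} embedded every closed Riemann surface conformally in $\R^3$, which is dimension $N$, and R\"uedy \cite{Ruedy} did the same for open ones. Ko \cite{Ko} treated Riemannian targets. Boukholkhal \cite{Bou} showed that a spacelike embedding of a closed orientable surface in a pseudo-Riemannian manifold of dimension $\ge3$ can be approximated by smooth conformal embeddings. These proofs rely on Teichm\"uller theory: a closed surface has finitely many conformal moduli, so an approximate solution can be corrected with Brouwer's theorem. For $n\ge3$ the moduli space has infinite dimension, and this method is not available. To our knowledge, the best bound in the literature is the one inherited from the isometric embedding theorems of Nash, Gromov and G\"unther \cite{Nash56,Gromov,Gunther}, namely $q=N+\max(2n,n+5)$. (Canonical conformal embeddings in much larger dimension are built in \cite{Su}.) We show that the theorems on surfaces extend to every dimension:

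\begin{theorem}\label{T1}
Let $(\Sigma,g)$ be a Riemannian manifold of dimension $n\ge3$, compact or not. Let $(M,h)$ be a pseudo-Riemannian manifold with $n_+$ spacelike and $n_-$ timelike dimensions, where
$$n_+\ge \frac{n(n+1)}2\qquad\text{or}\qquad n_-\ge\frac{n(n-1)}2 .$$
For every spacelike embedding $f:\Sigma\to M$, there is a smooth embedding $F:\Sigma\to M$ such that:
\begin{itemize}
\item $F^*h=\lambda g$ for a smooth positive function $\lambda$.
\item $F$ is isotopic to $f$ and arbitrarily $C^0$-close to it.
\end{itemize}
\end{theorem}

\begin{remark}
Closeness refers to the fine topology: the distance from $F(x)$ to $f(x)$ can be bounded by any given positive continuous function of $x$. For $n=2$, the condition on $(n_+,n_-)$ would read $\dim M\ge3$, which is the hypothesis of \cite{Bou}. The theorem covers all Riemannian targets of dimension $\ge N$ and all Lorentzian targets of dimension $\ge N+1$.
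\end{remark}

The main case is that of a Euclidean target, where the embedding $f$ always exists.

\begin{corollary}\label{C1}
Every Riemannian manifold of dimension $n\ge3$ has a smooth conformal embedding in $\R^{N}$. On the other hand, every $n$-manifold carries a metric with no smooth conformal immersion in $\R^{N-2}$.
\end{corollary}

For example, every Riemannian $3$-manifold embeds conformally in $\R^6$ and every $4$-manifold in $\R^{10}$, where the bound quoted above gives $\R^{14}$ and $\R^{19}$. The least dimension that works for all $n$-manifolds is therefore $N-1$ or $N$. We do not decide between these two values.

Our maps have too few normal directions to be free, so Nash's implicit function theorem does not apply. Its substitute, Proposition \ref{exact}, adapts the correction by small oscillations that was developed in \cite{OAI} to immerse closed surfaces isometrically in $\R^4$; see also \cite{Kallen}. The global argument is different from the one in \cite{OAI}. We first solve the Gauss equation over all of $\Sigma$, as an algebraic equation. We then enlarge, one ball at a time, the region where this solution is the second fundamental form of a conformal map. Each time we wiggle the boundary of the region, an idea borrowed from holonomic approximation \cite{Gromov,EM}.

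\subsection{Structure of the paper}
\begin{itemize}
\item Section 2 contains two corrugation lemmas, and the correction that turns an almost conformal map into a conformal one.
\item Section 3 studies the conformal Gauss equation. We show that it has global solutions, and that corrugations can move a solution in every direction.
\item Section 4 proves Theorem \ref{T1}.
\item Section 5 proves Corollary \ref{C1}.
\end{itemize}

\section{Almost conformal maps}

\subsection{Setting}
The normal bundle of $f$ contains a definite subbundle of rank at least $k$. Since $k\ge n$, and a bundle of rank $>n$ has a nowhere vanishing section, it contains one of rank exactly $k$. We replace $M$ by the exponential image of a small neighborhood of the zero section of this subbundle. From now on, $\dim M=N$, the map $f$ is proper, and $h$ has signature $(N,0)$ or $(n,k)$.

Let $J$ be the manifold of $1$-jets of spacelike immersions $\Sigma\to M$. Each such jet has a normal space $\cN$ of dimension $k$, on which $\langle\cdot,\cdot\rangle=\sg h$ is positive definite for a fixed sign $\sg=\pm1$. We write $S=S^2T^*\Sigma$, we denote by $\xi\beta\in S$ the symmetric product of two covectors, and by $H^\circ$ the $g$-traceless part of $H\in S$. A spacelike immersion $F$ has a second fundamental form $Q_F\in S\otimes\cN$, and it is conformal exactly when
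$$\Phi(F):=(F^*h)^\circ=0 .$$

For $Q\in S\otimes \cN$ and a covector $\xi$, consider the linear map
$$\sigma_\xi:T^*\Sigma\oplus\cN\to S^\circ,\qquad \sigma_\xi(\beta,v)=\big(\xi\beta-h(v,Q)\big)^\circ ,$$
from a space of dimension $N$ to a space of dimension $N-1$. We say that $\xi$ is \emph{good} for $Q$ if $\sigma_\xi$ is onto, and that $Q$ is \emph{regular} if it has a good covector. Almost every covector is then good. Dually, $\xi\ne0$ is good if and only if $Q$, seen as a map $S^2T\Sigma\to\cN$, is injective on the $(k-1)$-dimensional space
$$\cA_\xi=\{A\in S^2T\Sigma \;:\; \operatorname{tr}_gA=0,\ A\xi=0\}.$$
In particular, regularity depends only on the span in $S$ of the components of $Q$.

Once orientations are chosen, the signed maximal minors of $\sigma_\xi$ form a vector
$$\big(\beta(\xi,Q),u(\xi,Q)\big)\in\ker\sigma_\xi ,$$
which is polynomial in $(\xi,Q)$. Since $n\ge3$, the map $\beta\mapsto(\xi\beta)^\circ$ is injective for $\xi\neq0$. Hence $\xi$ is good if and only if $u(\xi,Q)\ne0$. All of this also holds for complex $\xi$ and $Q$.

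The constructions of this section take place in a coordinate ball $U\subset\Sigma$ whose closure lies in a chart, and the covectors $\xi$ are constant in this chart. We embed $M$ in some $\R^D$, with a tubular retraction $\pi$, and we extend $h$ by $\pi^*h$. A sum $F+W$ is always understood to be projected back to $M$ by $\pi$. Second fundamental forms of different maps are compared as $\R^D$-valued tensors. If $W=v+dF(X)$ with $v$ normal, then
\begin{equation}\label{taylor}
(F+W)^*h=F^*h+2\operatorname{sym}\nabla X^\flat-2h(v,Q_F)+h(\partial W,\partial W)+\cdots,
\end{equation}
where $\nabla$ and $\flat$ refer to $F^*h$. The omitted terms are smooth multiples of $W\cdot W$ and $W\cdot\partial W$.

We use families of objects depending on a parameter that tends to $0$, and conclusions are meant for small values of the parameter. Let $s\in(0,1]$ be a number and $\lambda$ a positive function, both depending on the parameter. We write $X=O_s(\lambda)$ if, for every $m\ge0$,
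$$\limsup\ \sup_x\ s^m|\partial^mX(x)|/\lambda(x)<\infty ,$$
and $X=o_s(\lambda)$ if all these upper limits vanish. Let $T\ge1$ be a function such that $sT$ is bounded and $T=O_s(T)$. A family $F$ is \emph{$(s,T)$-controlled} on an open set, which may vary with the parameter, if its $1$-jets stay in a fixed compact subset of $J$ and $\partial^2F=O_s(T)$. It is \emph{regularly} $(s,T)$-controlled if, in addition, $Q_F/T$ stays in a fixed compact set of regular forms.

\begin{remark}\label{emb}
Let $F$ be a spacelike embedding whose $1$-jets over $U$ lie in a compact set $\cK\subset J$, and let $F'=F$ outside a compact subset of $U$. Suppose that $|\partial F'-\partial F|$ is small in terms of $\cK$, and that $|F'-F|$ is small in terms of $F$. Then the segment from $F$ to $F'$ consists of spacelike embeddings. Indeed, the first condition separates nearby points and the second separates the others.
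\end{remark}

\subsection{Small corrugations}
The first construction changes the second fundamental form by an amount comparable to its size.

\begin{lemma}\label{small}
Let $F$ be $(s,T)$-controlled, let $\xi$ be a fixed covector, and let $\rho=\theta s$ with $\theta\to0$. Let $V(x,t)$ be a normal field and $\beta(x,t)$ a covector field, both $2\pi$-periodic in $t$, with $\beta$ of mean zero. Assume that
$$V=O_s(T),\qquad\beta=O_s(T^2),\qquad\sigma_\xi(\beta,V)=O_s(\theta T^2),$$
where $\sigma_\xi$ is defined by $Q_F$, and that the $t$-derivatives satisfy the same bounds. Let $m(x)$ be the mean of $h(V_t,V_t)$. Then there is a $(\rho,T)$-controlled family $F'$, equal to $F$ outside the supports of $V$ and $\beta$, such that $F'-F=O_\rho(\rho^2T)$, $F'^*h-F^*h=O_\rho(\rho^2T^2)$, and
\begin{align*}
Q_{F'}&=Q_F+\xi^2\otimes V_{tt}(x,\xi\cdot x/\rho)+O_\rho(\theta T),\\
\Phi(F')&=\Phi(F)+\rho^2m\,(\xi^2)^\circ+O_\rho(\theta\rho^2T^2).
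\end{align*}
\end{lemma}

\begin{proof}
Define a periodic tangent field $X(x,t)=O_s(T^2)$ by $X(x,0)=0$ and
$$X_t^\flat=\beta-\tfrac12\big(h(V_t,V_t)-m\big)\xi .$$
Put $F'=F+W$, where $W=\rho^2V+\rho^3dF(X)$ is evaluated at $t=\xi\cdot x/\rho$. Since $\rho T=O(\theta)$, we have
$$\partial W=\rho\,\xi\otimes V_t+O_\rho(\theta\rho T),\qquad \partial^2W=\xi^2\otimes V_{tt}+O_\rho(\theta T).$$
This gives the formula for $Q_{F'}$. By \eqref{taylor}, up to an error $O_\rho(\theta\rho^2T^2)$, the induced metric changes by
$$\rho^2\big(2\xi X_t^\flat-2h(V,Q_F)+h(V_t,V_t)\xi^2\big)=\rho^2\big(2\xi\beta-2h(V,Q_F)+m\xi^2\big).$$
It remains to take traceless parts.
\end{proof}

\subsection{Large corrugations}
The second construction is one stage of the Nash--Kuiper process.

\begin{lemma}\label{large}
Let $F$ be a family of spacelike embeddings whose $1$-jets over $U$ stay in a compact set. Let $E$ be a family of smooth traceless tensors tending uniformly to $0$. Let $\chi\in C_c^\infty(U,[0,1])$ and $\eta>0$ depend arbitrarily on the parameter. Then there is a family $F'$, whose $1$-jets over $U$ stay in a compact set, such that
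$$\big|\Phi(F')-(1-\chi^2)\Phi(F)-\chi^2E\big|\le\eta .$$
It is joined to $F$ by an arbitrarily $C^0$-small isotopy of spacelike embeddings, supported in $\operatorname{supp}\chi$.
\end{lemma}

\begin{proof}
Choose a constant $\lambda>0$, large if $\sg=1$ and small if $\sg=-1$, so that $\sg(\lambda g+E-F^*h)$ stays in a compact set of positive definite forms. Following Nash \cite{Nash54}, write this tensor as $\sum a_j^2\xi_j^2$, with a fixed finite list of covectors and bounded smooth coefficients. We add the terms $\sg\chi^2a_j^2\xi_j^2$ to the metric in turn. All intermediate metrics are uniformly positive.

To add $\sg a^2\xi^2$, let $e=dF(\xi^\sharp)/|\xi|^2$, let $\nu$ be a unit normal field, and let $r^2=|e|^2+\sg a^2$. If $\sg=1$, we use the loop
$$c(x,t)=r\cos(\alpha\cos t)\,e/|e|+r\sin(\alpha\cos t)\,\nu ,$$
in the manner of \cite{Kuiper}. If $\sg=-1$, we replace the outer $\cos$ and $\sin$ by $\cosh$ and $\sinh$, as in \cite{Bou}. The amplitude $\alpha$ is the smooth function of $a/|e|$ for which $c$ has mean $e$. The map $F+\rho\int_0^{\xi\cdot x/\rho}(c-e)\,dt$ has differential $dF+\xi\otimes(c-e)+O(\rho)$. As $\rho\to0$, its metric tends to $F^*h+\sg a^2\xi^2$, and its $1$-jets stay in a fixed compact set.

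If $\sg=-1$, the new map is a graph over the old one, and it remains so when $a$ is scaled down to $0$. If $\sg=1$, the bounds on the metrics already confine the $1$-jets to a compact set. We then divide each term into many equal ones and apply Remark \ref{emb}.
\end{proof}

\subsection{Exact correction}
The proof of the next result follows the scheme of \cite{OAI}. As multiples of $g$ are invisible to $\Phi$, the error may have any sign and the correction can be localized.

\begin{proposition}\label{exact}
Let $F$ be regularly $(s,T)$-controlled on the $s$-neighborhood of a compact set $Z$. Let $E=o_s(s^2T^2)$ be a traceless tensor supported in $Z$. Then there is a smooth map $F'$, equal to $F$ outside this neighborhood, such that
$$\Phi(F')=\Phi(F)+E,\qquad F'-F=o_s(s^2T).$$
\end{proposition}

\begin{proof}
Dilate the chart and $\R^D$ by $1/s$, and put $\eps=sT$. The function $\eps$ is bounded, and
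$$\eps=O_1(\eps),\qquad\partial^2F=O_1(\eps),\qquad E=o_1(\eps^2).$$
The derivatives of $g$, $h$ and $d\pi$ are now $O(s)$, hence $O(\eps)$. Let $\cK$ be a compact set of regular forms that contains a uniform neighborhood of the values of $Q_F/\eps$. Each estimate below, at a given order, uses only finitely many of the preceding bounds.

\smallskip
\emph{Step 1: one increment.} Let $0<\delta\le\tau\le\ell\le1$ with $\tau$ small, let $\theta=\tau/\ell$, and fix an integer $r$. Let $G$ be a map with $\partial^2G=O_\ell(\eps)$ and $Q_G/\eps\in\cK$, and let $e=O_\ell(\eps^2\delta^2)$ be traceless. We claim that there is a displacement $W$, supported within distance $\ell$ of $\operatorname{supp}e$, such that
\begin{equation}\label{incr}
W=O_\tau(\eps\delta\tau),\qquad \Phi(G+W)-\Phi(G)-e=O_\tau\big(\eps^2(\delta\theta^r+\delta^3/\tau)\big).
\end{equation}

Let $\Phi_1$ and $\Phi_2$ be the linear and quadratic parts of $\Phi$ at $G$, and define $\sigma_\xi$ with the form $Q_G/\eps$. For a complex amplitude $Y=\eps v-i\tau\eps^2dG(\beta^\sharp)$, formula \eqref{taylor} gives
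$$\Phi_1(e^{i\xi\cdot x/\tau}Y)=2\eps^2e^{i\xi\cdot x/\tau}\big(\sigma_\xi(\beta,v)+\tau P\beta\big),$$
where $P$ is a first order operator with coefficients $O_\ell(1)$. Where $\xi$ is uniformly good, $\sigma_\xi$ has a right inverse of size $O_\ell(1)$, while $\tau P$ gains a factor $\theta$. By $r$ successive corrections, which do not enlarge supports, we obtain the following on such a set.
\begin{enumerate}
\item[(a)] For each traceless $H=O_\ell(1)$, there is $Y=O_\ell(\eps)$ with $\Phi_1(e^{i\xi\cdot x/\tau}Y)=\eps^2e^{i\xi\cdot x/\tau}(H+O_\ell(\theta^r))$.
\item[(b)] For each function $a=O_\ell(1)$, there is $Y=\eps a\,u/|u|+O_\ell(\eps\theta)$ with $\Phi_1(e^{i\xi\cdot x/\tau}Y)=\eps^2e^{i\xi\cdot x/\tau}O_\ell(\theta^r)$. Here $u=u(\xi,Q_G/\eps)$.
\end{enumerate}

Near each point of $\cK$ we can find $N$ good covectors whose squares form a basis of $S$ in which $g$ has positive coordinates. Take a partition of unity by squares on $\cK$. We get a fixed finite list of covectors $\xi_j$ with the following property. For every $H=O_\ell(1)$ and every large constant $C$, we have $Cg+H=\sum a_j^2\xi_j^2$, where $a_j=O_\ell(1)$ and $\xi_j$ is uniformly good on $\operatorname{supp}a_j$. After multiplying the $a_j$ by a cutoff of size $O_\ell(1)$ that equals $1$ on $\operatorname{supp}H$, we still have $H^\circ=\sum a_j^2(\xi_j^2)^\circ$.

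Apply this to $H=\sg e/(\eps\delta)^2$, and form the waves
$$W_j=\sqrt2\,\delta\tau\lambda_j^{-1}\operatorname{Re}\big(e^{i\lambda_j\xi_j\cdot x/\tau}Y_j\big),$$
where the $\lambda_j$ are constants and $Y_j$ is given by (b) for $\lambda_j\xi_j$ and $a_j$. The non-oscillating part of $\sum\Phi_2(W_j)$ is $e+O_\ell(\theta\eps^2\delta^2)$. A second batch of waves, with $\delta\sqrt\theta$ in place of $\delta$ and a slightly larger cutoff, cancels this remainder up to $O_\ell(\theta^2\eps^2\delta^2)$. We use $r$ batches and call $W'$ the sum of all the waves.

Number all the waves consecutively. The constants $\lambda_j$ can be fixed in advance so that, for $i<j$, the covectors $\lambda_j\xi_j\pm\lambda_i\xi_i$ are uniformly good on the support of $W_j$: it suffices that they increase fast enough. Then $\Phi_2(W')$ is the sum of $e+O_\ell(\theta^r\eps^2\delta^2)$ and of finitely many oscillating terms, with good covectors and amplitudes $O_\ell(\eps^2\delta^2)$. By (a), there is $W''=O_\tau(\eps\delta^2)$ such that $\Phi_1(W'')$ cancels these terms up to $O_\tau(\theta^r\eps^2\delta^2)$. Put $W=W'+W''$. We have $\Phi_1(W')=O_\tau(\eps^2\delta\theta^r)$. The quadratic terms containing $W''$ and the cubic remainder are $O_\tau(\eps^2\delta^3/\tau)$. This proves \eqref{incr}.

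\smallskip
\emph{Step 2: iteration.} We construct maps $F_0=F,F_1,\dots$, together with scales $t_i$ and integers $p_i\ge7$. At stage $i$, write
$$t=t_i,\quad p=p_i,\quad r=30p,\quad\delta=t^p,\quad\ell=t^{1.1},\quad\tau=t^{1.2},\quad e_i=\Phi(F)+E-\Phi(F_i).$$
Let $b_m(i)$ be the least constant $b$ such that
$$|\partial^le_i|\le b\,\eps^2\delta^2t^{-l},\qquad|\partial^{l+3}F_i|\le b\,\eps\, t^{-l-1}\qquad(0\le l\le m).$$
We assume that $b_r(i)\le1$, that $t$ is small in terms of $p$, and that $|\partial^l(F_i-F)|\le2t_0\eps$ for $l\le2$.

Mollify $F_i$ and $e_i$ at scale $\ell$, with a kernel whose moments of orders $1,\dots,r+1$ vanish. Project the results to $M$ and to $S^\circ$, and call them $G$ and $e$. They satisfy the hypotheses of Step 1, with constants that depend on $p$ but not on $i$. We set $F_{i+1}=F_i+W$ and $t_{i+1}=\tau$, and we let $p_{i+1}$ be $p$ or $p+1$.

The new error $e_{i+1}$ consists of three terms: the error in \eqref{incr}, the difference $e_i-e$, and
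$$\Phi(F_i+W)-\Phi(F_i)-\Phi(G+W)+\Phi(G).$$
The last one is bilinear in the $1$-jets of $F_i-G$ and of $W$, with smooth coefficients. Now $\theta^r=(\ell/t)^r=t^{3p}$, and $(\tau/t)^l\le t^{3p}$ for $l\ge r$. The usual mollification estimates therefore give
$$\tau^l|\partial^l(e_i-e)|\le C\eps^2\delta^2t^{3p}(1+b_l(i)),\qquad \tau^l\big|\partial^l j^1(F_i-G)\big|\le C\eps\, t^{3p}(1+b_l(i)).$$
It follows that
$$\tau^l|\partial^le_{i+1}|\le C\eps^2t^{3p-1.2}(1+b_l(i)),\qquad\tau^{l+1}|\partial^{l+3}F_{i+1}|\le C\eps\,(\tau/t+\delta/\tau)(1+b_l(i)).$$
Since $3p-1.2-2.4(p+1)\ge0.6$, we obtain, for both choices of $p_{i+1}$,
\begin{equation}\label{rec}
b_m(i+1)\le C\,t^{0.2}\,(1+b_m(i)).
\end{equation}
Here $C$ depends on $p$, on $m$, and on a bound for $b_{m-1}(i)$, because the highest derivatives occur linearly in the chain rule. We also have
\begin{equation}\label{conv}
|\partial^l(F_{i+1}-F_i)|\le C\eps\delta\tau^{1-l}\le\eps t\qquad\text{for } l\le p/2 .
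\end{equation}

By \eqref{rec} and \eqref{conv}, our assumptions persist as long as $p$ is kept constant. In that case \eqref{rec} also shows, by induction on $m$, that $b_m(i)\to0$ for every $m$. After finitely many steps we can therefore raise $p$ by one and keep all the assumptions. We do so infinitely often. By \eqref{conv}, the maps $F_i$ converge in $C^\infty$ to a map $F'$ with $\Phi(F')=\Phi(F)+E$. The supports grow by at most $2\ell$ at each step, hence by less than $1/2$ in total.

Finally, for any $p_0$ and any sufficiently small $t_0$, the assumptions hold at stage $0$ once the parameter is small. Then $|\partial^l(F'-F)|\le2t_0\eps$ for $l\le p_0/2$. Letting $p_0\to\infty$ and $t_0\to0$ slowly with the parameter gives $F'-F=o_1(\eps)$.
\end{proof}

\section{Some geometry of the Gauss equation}

Let $\cW$ be the space of quadratic forms $\omega$ on $S$ that vanish on all squares $\xi^2$ and have $g$ in their kernel. We use the same letter for the associated bilinear form. Polarization gives
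\begin{equation}\label{bianchi}
\omega(ab,cd)+\omega(ac,bd)+\omega(ad,bc)=0 .
\end{equation}
The formula $\omega(H,H)=\omega^{ikjl}H_{ij}H_{kl}$ identifies $\cW$ with the space of algebraic Weyl tensors. The tensor $\omega(\xi^2,\cdot)$ lies in $\cA_\xi$. Conversely, every quadratic map $\xi\mapsto A(\xi)\in\cA_\xi$ has this form; this is the usual description of curvature tensors by their Jacobi operators.

If $Q\in S\otimes\cN$ has components $Q_a$ in an orthonormal basis of $\cN$, define $\gamma(Q)\in\cW^*$ by
$$\gamma(Q)(\omega)=\sum_a\omega(Q_a,Q_a).$$
Since the Weyl tensor is conformally covariant, the Weyl part of the Gauss equation of a conformal immersion reads
\begin{equation}\label{gauss}
\gamma(Q_F)=R(j^1F).
\end{equation}
Here $R$ is a smooth $\cW^*$-valued function on $J$, built from the curvatures of $g$ and $h$ and from the factor $\operatorname{tr}_g(F^*h)/n$. We call $Q$ \emph{flat} if $\gamma(Q)=0$.

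\subsection{Moving along lines}
On each fiber $S\otimes\cN$, consider the polynomial vector fields
$$w_\xi(Q)=\xi^2\otimes u(\xi,Q).$$
They give the directions in which Lemma \ref{small} can move a second fundamental form. The first assertion below is the conformal version of a classical fact, see \cite{BGY}.

\begin{lemma}\label{lines}
If $Q$ is regular, then $d\gamma_Q$ is onto. The trajectory of $w_\xi$ through $Q$ is the line $Q+t\,w_\xi(Q)$. It consists of regular forms, and $\gamma$ is constant on it.
\end{lemma}

\begin{proof}
If $\omega$ annihilates the image of $d\gamma_Q$, then $\omega(Q_a,\cdot)=0$ for all $a$. So $Q$ kills $\omega(\xi^2,\cdot)\in\cA_\xi$. This tensor then vanishes for all good $\xi$, and $\omega=0$.

Adding a term $\xi^2\otimes v$ to $Q$ is a column operation on $\sigma_\xi$ that does not change $u(\xi,Q)$. Hence the trajectory is a line, and $\xi$ is good all along it unless it is constant. Finally, $\langle u,Q\rangle$ lies in $\xi\,T^*\Sigma+\R g$, and $\omega(\xi^2,\cdot)$ vanishes on this space. So $\gamma$ is constant on the line.
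\end{proof}

\begin{proposition}\label{control}
At every regular $Q$, the fields $w_\xi$ and their iterated brackets span $\ker d\gamma_Q$.
\end{proposition}

\begin{proof}
For a family of analytic vector fields, the dimension of the space spanned by the fields and their brackets is constant along each orbit \cite{Nagano,Sussmann}. It is therefore enough to find, in each orbit of regular forms, one point where the $w_\xi$ span $\ker d\gamma$. Let $P_Q$ be the greatest common divisor of the components of $u(\cdot,Q)$, seen as complex polynomials in $\xi$.

\smallskip
\emph{Each orbit contains a form with $P_Q=1$.} Let $P$ have the least degree among the $P_Q$ of the orbit, and suppose that $P(\zeta)=0$ for some complex $\zeta\ne0$. Among the forms of the orbit with $P_Q=P$, choose one for which the rank of $\sigma_\zeta$ is largest. As $\zeta$ is not good, some nonzero $A\in\cA_\zeta$ annihilates the image of $\sigma_\zeta$.

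Let $z\neq0$ be a limit of normalized vectors $u(\xi,Q)$, as $\xi$ tends to $\zeta$ through good covectors. Then $(\beta,z)\in\ker\sigma_\zeta$ for some $\beta$. Both $z$ and $\bar z$ lie in the complex span of the vectors $u(\xi,Q)$ with $\xi$ real, and $\langle z,\bar z\rangle\ne0$. So there is a real $\xi_0$ such that, with $u_0=u(\xi_0,Q)$,
$$\langle z,u_0\rangle\ne0,\qquad A(\xi_0^2)\ne0 .$$
Put $Q_t=Q+t\,\xi_0^2\otimes u_0$. This changes $\sigma_\zeta$ by a map of rank one, which is nonzero on $\ker\sigma_\zeta$ and whose image is not in that of $\sigma_\zeta$. The rank thus increases for all $t\ne0$.

In an orthogonal basis of $\cN$ containing $u_0$, only one column of $\sigma_\xi$ depends on $t$. Hence $u(\cdot,Q_t)$ is affine in $t$, and the nonzero polynomial $\langle u(\cdot,Q_t),u_0\rangle$ does not depend on $t$. Up to scalars, $P_{Q_t}$ therefore takes finitely many values. A value taken twice divides $u(\cdot,Q_t)$ for every $t$, so it divides $P$, and it equals $P$ by minimality. Thus $P_{Q_t}=P$ for some $t\neq0$, which contradicts the choice of $Q$.

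\smallskip
\emph{If $P_Q=1$, the $w_\xi(Q)$ span $\ker d\gamma_Q$.} Let $L:S\to\cN$ represent a linear form that vanishes on all the $w_\xi(Q)$. Then $\langle L(\xi^2),u(\xi,Q)\rangle=0$ for all complex $\xi$. For good $\xi$, the map $Q$ is an isomorphism from $\cA_\xi$ onto $u(\xi,Q)^\perp$. So $L(\xi^2)=Q(A(\xi))$ for a unique $A(\xi)\in\cA_\xi$, which is holomorphic and homogeneous of degree $2$ in $\xi$. The covectors that are not good form a set of complex codimension at least $2$. By Hartogs' theorem, $A$ extends to a quadratic polynomial. Hence $A(\xi)=\omega(\xi^2,\cdot)$ with $\omega\in\cW$, and our linear form is $\frac12 d\gamma_Q(\cdot)(\omega)$. It vanishes on $\ker d\gamma_Q$.
\end{proof}

\subsection{A global flat form}
As in Cartan's theory of flat submanifolds \cite{Cartan}, a form $\sum_{j=1}^m\xi_j^2\otimes c_j$ is flat when the vectors $c_j\neq0$ are pairwise orthogonal. We call it \emph{standard} if $m=k-1$ and it is regular. Regularity is here a condition on the $\xi_j$ alone, and it holds generically because $\dim\cA_\xi=k-1$.

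A standard form leaves one normal direction free. Using it, we can switch on a new generic term and then switch off an old one. As the space of orthonormal $(k-1)$-frames in $\cN$ is connected, it follows that all standard forms lie in one connected component $\cD$ of the manifold of regular flat forms. This component is invariant under $O(n)\times O(k)$, so it defines a fiber bundle over $J$, still denoted by $\cD$.

\begin{proposition}\label{flat}
The bundle $\cD$ has a smooth section over $j^1f$.
\end{proposition}

The normal bundle of $f$ need not split into lines, so standard forms are not enough. We will let up to $n$ of the terms vanish at the same point, and then perturb. This requires two lemmas.

\begin{lemma}\label{generic}
Let $0\le r\le n$ and $m=k-r$. Given $\xi_1,\dots,\xi_m$, let $\cA$ be the space of complex traceless $A\in S^2T\Sigma$ with $A(\xi_j^2)=0$ for all $j$, and let $\cW_0=\{\omega\in\cW:\omega(\xi_j^2,\cdot)=0\text{ for all }j\}$. On a nonempty Zariski open set of $m$-tuples, the following hold.
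\begin{enumerate}
\item[(i)] The least dimension of $\cA\cap\cA_\xi$ is $\max(r-1,0)$.
\item[(ii)] For $1\le l\le n$, the cone of elements of $\cA$ of rank $\le l$ has dimension at most $\max\big(0,\,n-1+r-\binom{n-l+1}2\big)$.
\item[(iii)] $\cW_0=0$, unless $(n,m)=(4,2)$. In that case $\cW_0$ is spanned by one form, of signature $(2,2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
These properties are Zariski open. A generic condition $A(\xi_j^2)=0$ lowers the dimension of any cone of positive dimension. Applied to $\cA_\xi$, this gives (i). Applied to the cone of traceless tensors of rank $\le l$, of dimension $N-1-\binom{n-l+1}2$, it gives (ii). In the same way, each new generic covector lowers $\dim\cW_0$ as long as it is positive. So for (iii) we need one example with $m=k-n$. If $n=3$, then $\cW=0$.

Let $n=4$, and take an orthonormal basis with $\xi_1=e_1$. A Weyl tensor with $\omega(e_1^2,\cdot)=0$ has only the components $\omega_{1abc}=\sum_d\epsilon_{bcd}K_{ad}$, where the indices run over $2,3,4$ and $K$ is symmetric and traceless. Let $\xi_2$ lie in the span of $e_1,e_2$, and be neither parallel nor orthogonal to $e_1$. Then $\omega(\xi_2^2,\cdot)=0$ reads $K_{23}=K_{24}=K_{34}=0$ and $K_{33}=K_{44}$. Hence $\cW_0$ is a line. It is spanned by $H\mapsto H_{13}H_{24}-H_{14}H_{23}$.

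Let $n=5$, so that $m=5$. Take for the $\xi_i$ a basis $e_i$, $i\in\mathbb Z/5$, in which $g=\sum e_i^2+c\sum e_ie_{i+1}$ with $c\ne0$ small. For $\omega\in\cW_0$, relation \eqref{bianchi} shows that $x_{ij|ab}=\omega(e_ie_j,e_ae_b)$ vanishes unless the four indices are distinct. The equations $\omega(g,e_1e_3)=0$ and $\omega(g,e_1e_2)=0$ give $x_{13|45}=0$ and $x_{12|34}=-x_{45|12}$, and their cyclic shifts hold as well. As $5$ is odd, $x_{12|34}=0$. Also $x_{14|23}=0$, and so $x_{13|24}=0$ by \eqref{bianchi}. By cyclic symmetry, $\omega=0$.

We now pass from $n\ge5$ to $n+1$, which allows $n-1$ more covectors. Write the cotangent space as an orthogonal sum $E\oplus\R e_0$, and take an example $\xi_1,\dots,\xi_m$ that spans $E$. Choose a basis $e_1,\dots,e_n$ of $E$, with coordinates $x_1,\dots,x_n$, such that $x_1(\xi_j)\ne0$ for all $j$. We add the covectors $e_0$ and $e_0+e_i$ for $3\le i\le n$. Let $\omega\in\cW_0$. Since $\omega(e_0^2,\cdot)=0$, the restriction of $\omega$ to $S^2E$ is a Weyl tensor, so it vanishes by induction. Moreover $\omega(e_0a,e_0b)=0$ by \eqref{bianchi}. There remain the quadratic forms $q_i(\xi)=\omega(e_0e_i,\xi^2)$ on $E$. The new covectors give $q_i=0$ for $i\ge3$, and \eqref{bianchi} gives $\sum x_iq_i=0$. So $q_1=x_2L$ and $q_2=-x_1L$ for a linear form $L$. Since $q_2(\xi_j)=0$ for all $j$, we get $L=0$.
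\end{proof}

\begin{lemma}\label{connected}
Let $\xi_1,\dots,\xi_m$ be as in Lemma \ref{generic}, and let $Q=\sum\xi_j^2\otimes c_j$ with $c_j\ne0$ pairwise orthogonal. Then $Q$ has arbitrarily small neighborhoods in $\gamma^{-1}(0)$ whose regular part is nonempty and $(n-1)$-connected.
\end{lemma}

\begin{proof}
If $r\le1$, then $Q$ is regular by (i), and Lemma \ref{lines} applies. Assume $r\ge2$, and let $\cN_0$ be the orthogonal complement of the $c_j$, of dimension $r$. Let $c$ be the least even integer greater than $n$.

We first show that the complex forms $X=(X_1,\dots,X_r)\in S\otimes\cN_0$ for which $Q+X$ is not regular have codimension at least $c$. Let $K_i(\xi)$ be the subspace of $\cA\cap\cA_\xi$ killed by $X_1,\dots,X_i$, and let $d_i$ be its least dimension as $\xi$ varies. We have $d_0=r-1$. If $Q+X$ is not regular, then $d_r\ge1$, so $d_i=d_{i-1}>0$ for at least two indices $i$. For such an index, $X_i$ vanishes on the span $\cA'$ of the spaces $K_{i-1}(\xi)$ of least dimension. This span depends only on $X_1,\dots,X_{i-1}$. It thus suffices to show that $e=\dim\cA'$ exceeds $n/2$.

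Let $A(\xi)\neq0$ be a local holomorphic section of $K_{i-1}$. Differentiating $A(\xi)\xi=0$, we see that the image of $A(\xi)$ lies in $\cA'\xi$, so $A(\xi)$ has rank at most $e-1$. (This is a known bound for locally linearly dependent operators, see \cite{BS}.) The tensors $A(\xi)$ cannot stay on a fixed line, so they generate a cone of dimension at least $2$. If $e\le n/2$, then (ii) gives
$$\frac{(n+2)(n+4)}8\le\binom{n-e+2}2\le n-3+r\le2n-3 .$$
This is impossible, as $n^2-10n+32>0$.

The image of $d\gamma_Q$ is the annihilator of $\cW_0$. Let $Y$ be the set of forms $Q'$ such that $\gamma(Q')$ vanishes on a fixed complement of $\cW_0$. Near $Q$ it is an analytic manifold. As $d\gamma_Q$ vanishes on $S\otimes\cN_0$, the implicit function theorem shows that $Y$ contains a graph
$$\{Q+X+C(X)\},\qquad C(X)\in S\otimes\cN_0^\perp,\quad C(X)=O(|X|^2).$$
We complexify. Regularity is an open condition, and it is not affected by rescaling the $\cN_0$-components. Hence the tangent cone at $Q$ to the non-regular part of the graph consists of forms $X$ for which $Q+X$ is not regular. So this part has codimension at least $c$ in the graph. In a complex manifold, intersecting an analytic germ with a submanifold cannot increase its codimension. Therefore the non-regular forms have codimension at least $c$ in $Y$ near $Q$, and the same is true of the real points.

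If $\cW_0=0$, then $Y=\gamma^{-1}(0)$, and the lemma follows by general position because $c\ge n+1$.

There remains the case $n=r=4$, where $c=6$. Here $\gamma^{-1}(0)$ is the zero set of one function on $Y$, with a critical point at $Q$. By (iii), its Hessian has signature $(8,8)$ on $S\otimes\cN_0$. By the Morse lemma with parameters, the function is $|x|^2-|y|^2+\psi(z)$ in suitable coordinates, with $x,y\in\R^8$. Let $O$ be the part of its zero set where $|z|<\delta$ and $\min(|x|,|y|)<\delta$. The subset $O'\subset O$ where $x\ne0$ and $y\ne0$ is a hypersurface of $Y$, homeomorphic to the product of $S^7\times S^7$ with a ball. Its non-regular points have codimension at least $5$, so its regular part is $3$-connected. The regular part of $O$ is a manifold by Lemma \ref{lines}, and the complement of $O'$ has codimension at least $7$ in it. It is therefore $3$-connected too.
\end{proof}

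\begin{proof}[Proof of Proposition \ref{flat}]
We may assume that $\Sigma$ is connected. Consider the $k$-tuples of covectors all of whose subtuples of length $\ge k-n$ satisfy (i)--(iii), and take the Zariski interior of this set. Call a tuple \emph{general} if it can be completed to an element of this interior. Subtuples of a general tuple are general. A general tuple of length $<k$ stays general when we add a covector from a suitable dense open set.

We choose smooth triangulations $\mathcal T_1,\dots,\mathcal T_k$ of $\Sigma$ and, on each closed $n$-simplex of each of them, a covector field and a normal field, with the following properties:
\begin{itemize}
\item If simplices taken from distinct triangulations contain a point $x$, their covectors at $x$ form a general tuple and their normal vectors are linearly independent.
\item No point lies in the $(n-1)$-skeleta of more than $n$ of the triangulations.
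\end{itemize}
This is done by induction on $j$. Near each point, the first property imposes finitely many dense open conditions on the new fields. We take $\mathcal T_j$ subordinate to the resulting cover, and in general position with respect to the previous triangulations.

Let $\chi_j$ be the distance to the $(n-1)$-skeleton of $\mathcal T_j$. Where $\chi_j>0$, let $\xi_j$ and $v_j$ be the fields of the simplex of $\mathcal T_j$ containing the point. The linear map $P_x:\R^k\to\cN$ given by $e_j\mapsto\chi_jv_j$ depends continuously on $x$. Write its polar decomposition as $P_x=O_x|P_x|$, where $O_x$ is a partial isometry. The vectors $O_xe_j$ with $\chi_j(x)>0$ are orthonormal. They are also continuous in $x$: if $\chi_j(y)>0$, then $e_j=|P_y|a$ for some $a$, and
$$O_xe_j=P_xa+O_x(|P_y|-|P_x|)a\longrightarrow O_ye_j\qquad\text{as }x\to y.$$
Hence $Q=\sum\chi_j\,\xi_j^2\otimes Oe_j$ is a continuous flat section, and Lemma \ref{connected} applies to each of its values.

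The flat forms make up a locally trivial bundle. On a sufficiently fine triangulation, Lemma \ref{connected} lets us build a regular flat section as close to $Q$ as we like, skeleton by skeleton, since only spheres of dimension $\le n-1$ have to be filled. At a point where all the $\chi_j$ are positive, $Q$ lies in $\cD$. So the new section lies in $\cD$ at this point, and hence everywhere. Finally, we smooth it.
\end{proof}

\subsection{Solutions near infinity}
Very large solutions of \eqref{gauss} are almost flat. Write $Q=Q'/c$ with $|Q'|=1$ and $c>0$, so that the equation becomes $\gamma(Q')=c^2R$. Let $\cD_1$ be the set of unit forms in $\cD$. By Lemma \ref{lines} and homogeneity, the restriction of $\gamma$ to the unit sphere is a submersion along $\cD_1$. So the solutions $(Q',c)$ with $c\ge0$ form, near $\cD_1\times\{0\}$, a manifold with boundary $\cD_1$, and both submerse onto $J$.

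Flowing along a vertical inward vector field, we fix a collar
$$\overline\cV\cong\cD_1\times[0,1),$$
where the identification preserves the projections to $J$. Its interior $\cV$ is an open subset of the manifold of regular solutions of $\gamma(Q)=R$. For $A\in\cD$, we denote by $[A]$ the corresponding boundary point. A solution is close to $[A]$ in $\overline\cV$ when its norm is large and its direction is close to that of $A$.

Since $\overline\cV\to J$ is a fiber bundle, a section over $j^1F$ can be \emph{carried over} to a map that is $C^1$-close to $F$, and two nearby sections can be \emph{patched} with a cutoff function. Both operations cause uniformly small changes as long as the values involved stay near a fixed compact set.

\section{Proof of Theorem \ref{T1}}

We call a triple $(F,Q,C)$ \emph{admissible} if $F:\Sigma\to M$ is a spacelike embedding, $Q$ is a smooth section of $\cV$ over $j^1F$, and $C\subset\Sigma$ is a compact set near which $F$ is conformal and $Q=Q_F$. The proof goes as follows:
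\begin{itemize}
\item Proposition \ref{flat} gives an admissible triple $(f,Q,\emptyset)$.
\item By giving $C$ a wiggled boundary, we can follow any homotopy of $Q$ outside $C$.
\item We use this to make $Q$ large and almost standard on the part of a ball that lies outside $C$.
\item Then $k-1$ successive corrugations, followed by Proposition \ref{exact}, add the ball to $C$.
\end{itemize}

\subsection{Wiggling the boundary}

\begin{proposition}\label{wall}
Let $(F,Q,C)$ be admissible. Let $Q_t$, $t\in[0,1]$, be a smooth homotopy of sections of $\cV$ over $j^1F$, with $Q_0=Q$ and with compact support in a coordinate ball $U$. Then there is an admissible triple $(F',Q',C')$ such that:
\begin{itemize}
\item $C\subset C'$, and $(F',Q')=(F,Q)$ outside a compact subset of $U$.
\item $F'$ and $F'^*h$ are arbitrarily $C^1$-close to $F$ and $F^*h$.
\item On $\Sigma\setminus C'$, the section $Q'$ is arbitrarily $C^0$-close to $Q_1$.
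\end{itemize}
\end{proposition}

\begin{proof}
Assume first that the homotopy is \emph{elementary}, meaning that $Q_t=Q+t\mu\,w_\xi(Q)$ with $\mu\in C_c^\infty(U)$. Let $\Omega$ be an open neighborhood of $C$ on which $F$ is conformal and $Q=Q_F$. Choose a smooth function $y$ on $\Sigma$ such that $y<-1$ on $C$ and $\{y\le3\}$ is a compact subset of $\Omega$.

Let $b:\R\to[0,1]$ be a smooth function with $b(0)=1$, supported in a small interval. The mean $\bar b(y)$ of $t\mapsto b(y-\cos t)$ is uniformly as small as we wish if this interval is short enough. Let $\Gamma(y,t)$ be the periodic function of mean zero with
$$\Gamma_{tt}=b(y-\cos t)-\bar b(y).$$
It vanishes for $|y|\ge2$. So the pair
\begin{equation}\label{profile}
(\beta,V)=\mu\,\Gamma(y,t)\,\big(\beta(\xi,Q_F),u(\xi,Q_F)\big)\in\ker\sigma_\xi
\end{equation}
is supported in a compact set $Z\subset\Omega\cap U$. Let $m$ be the mean of $h(V_t,V_t)$.

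We let $\rho\to0$ and proceed in three moves, all with $T=1$. First, Proposition \ref{exact} at a fixed scale gives maps $F_\rho\to F$ in $C^\infty$ with $\Phi(F_\rho)=\Phi(F)-\rho^2m(\xi^2)^\circ$. Next, we apply Lemma \ref{small} to $F_\rho$, with \eqref{profile} computed from $Q_{F_\rho}$. The value of $\Phi$ on the result differs from $\Phi(F)$ by a term $o_\rho(\rho^2)$ supported in $Z$. By Lemma \ref{lines}, the result is regularly $(\rho,1)$-controlled near $Z$. Finally, we remove this term by Proposition \ref{exact} at scale $\rho$. We get embeddings $F'$ with $\Phi(F')=\Phi(F)$, such that $F'\to F$ and $F'^*h\to F^*h$ in $C^1$. On $\Omega$ they satisfy
$$Q_{F'}=Q+\big(b(y-\cos(\xi\cdot x/\rho))-\bar b(y)\big)\,\mu\,w_\xi(Q)+o(1).$$

Extend $\xi\cdot x$ to a smooth function on $\Sigma$, and put
$$C'=\{y\le\cos(\xi\cdot x/\rho)\}.$$
Then $C\subset C'\subset\Omega$. Let $\hat b$ be the function equal to $b(y-\cos(\xi\cdot x/\rho))$ on $C'$ and to $1$ elsewhere. It is continuous because $b(0)=1$. The section $x\mapsto Q_{\hat b(x)}(x)$ of $\cV$ equals $Q_1$ outside $C'$, and it is as close as we wish to $Q_{F'}$ near $C'$. We carry it over to $F'$, smooth it, and patch it with $Q_{F'}$ near $C'$. This gives $Q'$.

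\smallskip
For a general homotopy, consider the restriction of $\cV$ to $j^1F(U)$ and, on it, the vertical vector fields $\mu\,w_\xi$, where $\mu$ is now any compactly supported function of $(x,Q)$. For a vector field $Y$, and $\mu'=1$ near $\operatorname{supp}\mu$, we have
$$\mu[Y,w_\xi]=[\mu Y,\mu'w_\xi]+(w_\xi\mu)Y.$$
By induction and Proposition \ref{control}, the fields $\mu w_\xi$ therefore generate the Lie algebra of all compactly supported vertical fields. The homotopy $Q_t$ is induced by the flow of a time-dependent field in this algebra.

We argue as in Chow's theorem. We freeze this field on short time intervals, and we apply the product formulas for the flows of a sum and of a bracket. This shows that $Q_1$ is uniformly approximated by sections $\Psi_l\circ\dots\circ\Psi_1\circ Q$, where each $\Psi_i$ is the time-one map of a field $\mu w_\xi$. By Lemma \ref{lines}, $\Psi_i$ moves any section by an elementary homotopy inside $\cV$. Extending the functions $\mu$, we may regard the $\Psi_i$ as continuous maps defined over a neighborhood of $j^1F$. It remains to apply the elementary case $l$ times, with sufficiently small errors.
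\end{proof}

\subsection{Adding a ball}
Put $L=k-1$. Every point of $\Sigma$ is the center of a coordinate ball $U$ with constant covectors $\xi_1,\dots,\xi_L$ that define standard forms at all points of $\overline U$. We fix such a ball, and smaller concentric balls $B\Subset B'\Subset B''\Subset U$.

\begin{proposition}\label{fill}
If $(F,Q,C)$ is admissible, there is an admissible triple $(F',Q',C\cup\overline B)$ such that $F'$ is joined to $F$ by an arbitrarily $C^0$-small isotopy supported in $U$.
\end{proposition}

\begin{proof}
All objects depend on a parameter $\theta\to0$, and they are chosen in the order in which they appear. We put
$$\theta_j=\theta^{3^{L-j}}\quad(0\le j\le L),\qquad\eta=\theta_0 .$$
We use the loop $b=(b_1,b_2)=(\cos(\alpha\cos t),\sin(\alpha\cos t))$, where $\alpha\approx2.4$ is the first zero of the Bessel function $J_0$. It has mean zero. Since $\alpha<\pi$, there is $c>0$ such that
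\begin{equation}\label{loop}
|(K,0)+\tau b(t)|\ge c\,(K+\tau)\qquad\text{for all }K,\tau\ge0 .
\end{equation}
Let $\Gamma=(\Gamma_1,\Gamma_2)$ be the periodic map of mean zero with $\Gamma''=b$, and let $\kappa$ be the mean of $\sg|\Gamma'|^2$.

\smallskip
\emph{Step 1: making $Q$ almost standard.} Take an orthonormal normal frame $\nu_0,\dots,\nu_L$ over $U$, and let $A=\sum_{j=1}^L\xi_j^2\otimes\nu_j$. The fibers of $\cD$ are connected and $U$ is contractible. So, for a large constant $K$, we can deform $Q$ in $\cV$, with compact support in $U$, to a section of the form $K(A+o(1))$ on $B''$. By Proposition \ref{wall}, we get admissible triples $(F_0,Q_0,C_0)$ with $C\subset C_0$, and constants $K\to\infty$, such that $F_0\to F$ and $F_0^*h\to F^*h$ in $C^1$, and
$$|Q_0-KA|\le\eta K\qquad\text{on }B''\setminus C_0 .$$
Here and in Step 2, the frame $(\nu_j)$, and with it the form $A$, is carried along the isotopies.

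\smallskip
\emph{Step 2: preparing the metric.} Choose open sets $C_0\subset\Omega_1\Subset\Omega_2\Subset\Omega$ such that $F_0$ is conformal and $Q_0=Q_{F_0}$ on $\Omega$. Let $\psi:\Sigma\to[0,1]$ be smooth, equal to $0$ near $C_0$ and to $1$ outside $\Omega_1$. For a small constant $a_0>0$, put
$$a=a_0\psi,\qquad E=-\kappa\,a^2\sum_{j=1}^L(\theta_1\cdots\theta_j)^2(\xi_j^2)^\circ .$$
Keeping $\theta$ fixed and letting $a_0\to0$, we apply Proposition \ref{exact} to $F_0$ and to a cutoff of $E$. For $a_0$ small enough, this achieves $\Phi=E$ on $\Omega_2\cap B'$, by an arbitrarily $C^2$-small change with compact support in $(\Omega\cap B'')\setminus C_0$. We then apply Lemma \ref{large}, with precision $\eta a_0^2$ and with a function $\chi$ supported in $B''\setminus\overline\Omega_1$ and equal to $1$ on $B'\setminus\Omega_2$.

We obtain embeddings $F_1$, equal to $F_0$ outside a compact subset of $B''\setminus C_0$, whose $1$-jets over $U$ stay in a fixed compact set. On $B'$ we have $|\Phi(F_1)-E|\le\eta a_0^2$. On $(\Omega_1\cap B')\setminus C_0$ we have
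$$\Phi(F_1)=E,\qquad|Q_{F_1}-KA|\le2\eta K,\qquad|\partial^2F_1|=O(K).$$
The last bound uses that the induced metric is bounded in $C^1$ there.

\smallskip
\emph{Step 3: corrugating.} We now choose $\rho>0$, very small compared with all the previous data, and we set
$$\tau=a/\rho,\qquad T=K+\tau .$$
Since $a\ge0$, we have $|\partial a|\le C\sqrt a\le C\sqrt{\rho T}$ on $B'$, with $C$ independent of $\rho$. So $T=O_\rho(T)$ if $\rho$ is small enough. Outside $\Omega_1$, the function $T\ge a_0/\rho$ dominates every quantity chosen before $\rho$. Hence, on $B'\setminus C_0$, the family $F_1$ is $(\rho,T)$-controlled, $\nu_j=O_\rho(1)$, and
\begin{equation}\label{start}
Q_{F_1}=KA+O_\rho(\eta T),\qquad\Phi(F_1)=E+O_\rho(\eta\rho^2T^2).
\end{equation}

Define scales $s_0=\rho$ and $s_j=\theta_js_{j-1}$. The exponents were chosen so that
\begin{equation}\label{scales}
\theta_js_j^2=\theta s_L^2\qquad(0\le j\le L).
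\end{equation}
Starting from $\mu_0=\nu_0$, define successively
$$c_j=K\nu_j+\tau\big(b_1(t)\nu_j+b_2(t)\mu_{j-1}\big),\qquad t=\xi_j\cdot x/s_j ,$$
and let $\mu_j$ be the image of $c_j/|c_j|$ under the quarter turn of the plane $(\nu_j,\mu_{j-1})$. Thus each corrugation borrows the one free normal direction, and hands a new one to the next. The vectors $c_1,\dots,c_j,\mu_j,\nu_{j+1},\dots,\nu_L$ are pairwise orthogonal. By \eqref{loop}, we have $cT\le|c_j|\le T$ and $\mu_j=O_{s_j}(1)$.

We construct $(s_j,T)$-controlled maps $G_j$ on $B'\setminus C_0$, starting from $G_0=F_1$, such that
\begin{equation}\label{ind}
Q_{G_j}=\sum_{i\le j}\xi_i^2\otimes c_i+K\sum_{i>j}\xi_i^2\otimes\nu_i+O_{s_j}(\theta_jT),\qquad\partial(G_j-F_1)=O_{s_j}(\theta_1).
\end{equation}
Given $G_{j-1}$, let $V$ be the projection of $\tau(\Gamma_1\nu_j+\Gamma_2\mu_{j-1})$ to its normal bundle. The projection changes this field by $O_{s_{j-1}}(\theta_1T)$. Put $\beta=\sg K\tau\Gamma_1\xi_j$, which has mean zero. By orthogonality and \eqref{ind}, we have
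$$h(V,Q_{G_{j-1}})=\xi_j\beta+O_{s_{j-1}}(\theta_jT^2),$$
and the mean of $h(V_t,V_t)$ is $\kappa\tau^2+O_{s_{j-1}}(\theta_jT^2)$. Lemma \ref{small}, with covector $\xi_j$ and ratio $\theta_j$, gives a map $G_j$ that satisfies \eqref{ind} and
$$\Phi(G_j)=\Phi(G_{j-1})+\kappa\,s_j^2\tau^2(\xi_j^2)^\circ+O_{s_j}(\theta_js_j^2T^2).$$

Since $s_j\tau=a\,\theta_1\cdots\theta_j$, the main terms add up to $-E$. By \eqref{start} and \eqref{scales}, we find
$$\Phi(G_L)=O_{s_L}(\theta s_L^2T^2),\qquad Q_{G_L}/T=\sum_{j=1}^L\xi_j^2\otimes c_j/T+o(1).$$
The last sum stays in a fixed compact set of standard forms. So $G_L$ is regularly $(s_L,T)$-controlled. Moreover, $G_L=F_0$ on a neighborhood of $C_0$ that does not depend on $\rho$.

Let $\zeta\in C_c^\infty(B',[0,1])$ be a fixed function equal to $1$ near $\overline B$. We apply Proposition \ref{exact} to $G_L$ and to the tensor $-\zeta\,\Phi(G_L)$. This gives a map $G$ on $B'$ that is conformal near $\overline B$, equals $F_0$ near $C_0$, and satisfies $Q_G=Q_{G_L}+o(T)$. The difference $G-F_1$ is $o(\rho)$ in $C^0$ and $o(1)$ in $C^1$. We cut it off near $\partial B'$ with a fixed function, and obtain a map $F'$ on $\Sigma$ that is conformal near $C\cup\overline B$. By Remark \ref{emb}, if $\rho$ was chosen small enough, $F'$ is a spacelike embedding joined to $F_1$ by a small isotopy.

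\smallskip
\emph{Step 4: the new section.} On $B''\setminus C_0$, the sections $Q_0$ and $[A]$ of $\overline\cV$ are $o(1)$-close. We patch them into a section equal to $Q_0$ near $C_0$ and outside $B''$, and equal to $[A]$ near the closure of the set where $F_1\ne F_0$ or $\zeta a\ne0$. As $A$ was carried along the isotopies, we may regard it as a section over $j^1F_1$.

Where $\zeta a\ne0$, we replace $[A]$ by $[\sum\xi_j^2\otimes c_j]$, with the $c_j$ now computed from $\zeta\tau$ instead of $\tau$. These forms are standard, their classes stay in a fixed compact subset of $\cD_1$, and they reduce to $KA$ where $\zeta a=0$. We carry the resulting section over to $F'$. Near $C\cup\overline B$, the form $Q_{F'}$ solves \eqref{gauss}. Since $T\ge K\to\infty$, it is $o(1)$-close to our section in $\overline\cV$, and the two agree near $C_0$. We patch them, and then push the result off the boundary along the collar, away from $C\cup\overline B$. For small $\theta$, this gives the required section $Q'$.
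\end{proof}

\subsection{Conclusion}
Cover $\Sigma$ by a finite or countable family of balls $B_i\Subset U_i$ as above, with $(U_i)$ locally finite. By Proposition \ref{flat}, the bundle $\cV$ has a section $Q$ over $j^1f$, and the triple $(f,Q,\emptyset)$ is admissible. We apply Proposition \ref{fill} to $B_1,B_2,\dots$ in turn. After $i$ steps, the embedding is conformal near $\overline B_1\cup\dots\cup\overline B_i$.

On each compact set, the map changes only finitely many times. The limit $F$ is therefore a smooth, injective, conformal spacelike immersion. As the successive isotopies are arbitrarily small, their concatenation stays in any given fine $C^0$-neighborhood of $f$. Since $f$ is proper, we may assume that this neighborhood consists of proper maps. Then $F$ is an embedding isotopic to $f$, and Theorem \ref{T1} is proved. \qed

\section{Proof of Corollary \ref{C1}}

By Whitney's theorem \cite{Whitney}, $\Sigma$ embeds in $\R^{2n}$, and $2n\le N$ for $n\ge3$. Theorem \ref{T1} with $M=\R^N$ gives the first assertion.

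The second is the classical count of jets. The $r$-jet at a point of a metric $\lambda F^*g_{euc}$, with $F$ valued in $\R^{N-2}$, is a polynomial function of the $(r+1)$-jet of $F$ and of the $r$-jet of $\lambda$. For large $r$, we have
$$(N-2)\binom{n+r+1}n+\binom{n+r}n<N\binom{n+r}n .$$
The right side is the dimension of the space of $r$-jets of metrics. Hence almost every such jet is not of this form, and a metric having one of them at some point has no smooth conformal immersion in $\R^{N-2}$. \qed

\end{document}
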